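\documentclass[letterpaper]{amsart}

\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\title[Failure of the Jensen-Varadhan Principle]{Failure of the Jensen-Varadhan Principle for the Inhomogeneous ASEP and Stochastic Six-Vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Jensen-Varadhan principle asserts that the large deviations of a driven lattice gas on the Euler scale are measured by the production of a single convex entropy. We show that it is generically false for the asymmetric simple exclusion process (ASEP) with periodic jump rates. For every asymmetry it fails, whatever the flux and entropy, on an open dense set of rates, and it also fails for the stochastic six-vertex models that approximate these processes. In the totally asymmetric case it holds only if the rates are constant. It further fails for the translation-invariant $K$-exclusion process, for every $K \ge 2$.
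\end{abstract}

\maketitle

\section{Introduction}

On the Euler scale, the density of a one-dimensional driven lattice gas typically follows the entropy solution of a conservation law $\partial_t u + \partial_x H(u) = 0$. For the totally asymmetric simple exclusion process (TASEP), Jensen \cite{J} and Varadhan \cite{V} discovered that the other weak solutions describe large deviations. The exponential cost of such a solution is the positive part of its entropy production. The full large deviation principle for the TASEP was established by Quastel and Tsai \cite{QT}.

The \emph{Jensen-Varadhan functional} depends on the model only through two functions of the density, a flux and an entropy. It has therefore come to serve as a general description of Euler-scale fluctuations. Bodineau and Derrida \cite{BD} related it to the strong drive limit of macroscopic fluctuation theory, and Bahadoran \cite{B} derived quasi-potentials from it. For general fluxes it arises from conservation laws with vanishing noise and viscosity \cite{BBMN, M}. It is also consistent with the exact rate functions for the current in the TASEP \cite{Jo, S1} and the asymmetric simple exclusion process (ASEP) \cite{DZ}.

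Those particle systems have product stationary measures, which supply the entropy. Such measures also underlie the moment generating function identities that give sharp tail bounds for growth models; see \cite{KSZ} for a recent account. Most lattice gases do not have them. Two basic examples are the ASEP with periodic jump rates and the $K$-exclusion process \cite{S2}. It is natural to expect that these obey the same principle, with a flux and an entropy that one merely cannot compute.

The first example also arises in integrable probability. The \emph{stochastic six-vertex model} admits inhomogeneity parameters that preserve its solvability \cite{BP}, and it degenerates to the ASEP, as predicted in \cite{BCG} and proved by Aggarwal \cite{A}. As pointed out in \cite{A}, no analog of these parameters is known for the ASEP itself. One may then ask how much of the structure of the ASEP survives when its rates vary in space.

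In this paper we show that the Jensen-Varadhan principle does not survive. For every asymmetry, an open dense set of periodic rates violates it. For the TASEP every nonconstant periodic sequence of rates violates it, and so does $K$-exclusion for each $K \ge 2$. In all these cases we exclude every flux and every entropy at once, so nothing has to be known about the stationary measures. We are not aware of an earlier counterexample among one-dimensional attractive systems with bounded occupation numbers. (For zero-range processes, where occupation numbers are unbounded, condensates can be cheaper than weak solutions \cite{CGP}.)

The proof rests on an inequality. We define a free energy $\Lambda(\alpha, \beta)$ by charging $\alpha$ for each hole and $\beta$ for each particle that passes a bond. The Jensen-Varadhan principle forces $\Lambda$ to be submodular, and we show that it is not. Along the way we prove that $\Lambda$ is continuous under the degeneration of \cite{A}, which carries that degeneration to the scale of large deviations.

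Section \ref{Results} defines the models and states the theorems, and Section \ref{FreeEnergy} reduces them to four propositions. The submodularity is derived in Section \ref{Quadrangle}. Sections \ref{Graphs} and \ref{Blocks} establish the existence and continuity of $\Lambda$. Section \ref{Modulation} treats slowly modulated rates, and Section \ref{Total} treats the totally asymmetric case.

\section{Results}
\label{Results}

\subsection{The Inhomogeneous ASEP}
\label{Exclusion}

A \emph{height function} is a map $h : \Z \to \Z$ such that $\eta(x) = h(x-1) - h(x) \in \{0, 1\}$ for each $x$. Site $x$ holds a particle if $\eta(x) = 1$, and a hole otherwise. \emph{Bond $x$} joins the sites $x$ and $x+1$. A \emph{right mark} at bond $x$ moves a particle from $x$ to $x+1$ if this is possible, and a \emph{left mark} does the opposite. These replace $h(x)$ by
\begin{equation}
\label{marks}
\min \{ h(x-1), h(x+1) + 1 \} \qquad \text{and} \qquad \max \{ h(x-1) - 1, h(x+1) \},
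\end{equation}
respectively.

Let $\mathcal{R}$ be the set of periodic sequences $r = (r_x)_{x \in \Z}$ of positive numbers, of any period, with the supremum norm. Fix $r \in \mathcal{R}$ and $q \in [0, 1)$. In the \emph{ASEP with parameters $(q, r)$}, right and left marks arrive at bond $x$ as independent Poisson processes of rates $r_x$ and $q r_x$.

Set $w_y(x) = \max\{y - x, 0\}$, and let $h_t$ be the height function at time $t$ started from the \emph{step initial data} $w_0$. Then the current $h_t(x)$ counts the particles to the right of bond $x$, and $h_t(x) + x$ counts the holes to its left.

In the \emph{$K$-exclusion process} each site holds at most $K$ particles. One particle moves from a site to its right neighbor at rate $1$, provided that the former is not empty and the latter is not full. Replacing each site by $K$ consecutive sites identifies this process with the case
\begin{equation}
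\label{kexclusion}
q = 0; \qquad r_x = 1 \text{ if } K \text{ divides } x; \qquad r_x = \infty \text{ otherwise}.
\end{equation}
We always use this identification, which only rescales space and density by $K$.

\subsection{The Stochastic Six-Vertex Model}
\label{Vertex}

Let $\varepsilon \in (0, 1]$ satisfy $2 \varepsilon \max r_x \le 1$. Consider up-right paths in $\Z_{>0}^2$, one entering each row from the left, that share no edges. A path arriving alone at the vertex $(i, j)$ continues straight with probability $\varepsilon r_{i-j}$ if it is horizontal, and with probability $\varepsilon q r_{i-j}$ if it is vertical. Otherwise it turns. This is the \emph{stochastic six-vertex model with parameters $(q, r, \varepsilon)$}.

Sampling it along antidiagonals gives an evolution of height functions. At time $\varepsilon n / 2$, for $n \ge 1$, each bond $x \equiv n \pmod 2$ independently receives a right mark with probability $\varepsilon r_x$, a left mark with probability $\varepsilon q r_x$, and otherwise no mark. We again write $h_t$ for the evolution of $w_0$. Then $h_{\varepsilon (i+j)/2}(i - j)$ is the number of paths that pass below and to the right of the point $(i + \frac12, j + \frac12)$. We regard the ASEP as the case $\varepsilon = 0$.

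\subsection{The Jensen-Varadhan Principle}
\label{Principle}

A \emph{flux} is a Lipschitz function $H : [0,1] \to \R$ with $H(0) = H(1) = 0$. An \emph{entropy} is a continuous convex function on $[0,1]$. We only use its second derivative, which is a measure $m$ on $(0,1)$ with $\int \rho (1 - \rho) \, m(d\rho) < \infty$.

A \emph{weak solution} is a Lipschitz function $g$ on $[0,1] \times \R$ with $g(0, x) = \max\{-x, 0\}$, such that $u = -\partial_x g \in [0,1]$ and $\partial_t g = H(u)$ almost everywhere. Its entropy production at level $\rho$ is the distribution
\[
\mu_\rho = - \partial_t (u \wedge \rho) - \partial_x H(u \wedge \rho)
\]
on $(0,1) \times \R$, and its production of the given entropy is $\int \mu_\rho \, m(d\rho)$. For a distribution $\mu$, let $\| \mu^+ \|$ be the supremum of $\langle \mu, \psi \rangle$ over test functions $0 \le \psi \le 1$. Define
\[
\mathcal{I}_{\mathrm{JV}}(g) = \bigg\| \Big( \int \mu_\rho \, m(d\rho) \Big)^+ \bigg\|; \qquad \mathcal{I}_{\mathrm{kin}}(g) = \int \| \mu_\rho^+ \| \, m(d\rho).
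\]
The first is the functional of \cite{J, V}, which is intended for concave $H$. The second is its version for general $H$ from \cite{BBMN, M}.

\begin{definition}
\label{jv}
A model \emph{satisfies the Jensen-Varadhan principle} if there exist a flux and an entropy for which the following holds, either with $\mathcal{I} = \mathcal{I}_{\mathrm{kin}}$, or with $H$ concave and $\mathcal{I} = \mathcal{I}_{\mathrm{JV}}$. For all $a, b > 0$ and $v = a - b$, every limit point of $t^{-1} \log \P [ h_t (\lfloor vt \rfloor) \le bt ]$ as $t \to \infty$ lies in the interval
\[
\Big[ - \inf_{g(1, v) < b} \mathcal{I}(g), \ - \inf_{g(1, v) \le b} \mathcal{I}(g) \Big],
\]
where $g$ ranges over weak solutions. Otherwise the model \emph{violates} the principle.
\end{definition}

This requirement is deliberately weak. It is the one-point consequence of a large deviation principle for the trajectory $N^{-1} h_{Nt}(Nx)$, with speed $N$ and with rate function equal to $\mathcal{I}$ on weak solutions and infinite elsewhere. A violation therefore rules out any such large deviation principle.

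\subsection{Violation Results}

\begin{thm}
\label{generic}
For each $q \in [0, 1)$ there is an open dense set $\mathcal{V}_q \subset \mathcal{R}$ with the following properties.
\begin{enumerate}
\item If $r \in \mathcal{V}_q$, then the ASEP with parameters $(q, r)$ violates the Jensen-Varadhan principle. So does the stochastic six-vertex model with parameters $(q, r, \varepsilon)$, for all sufficiently small $\varepsilon$.
\item Let $r \in \mathcal{R}$, and let $\theta : \R \to (0, \infty)$ be continuous, $1$-periodic, and nonconstant. Then $\big( \theta(x/N) r_x \big)_{x \in \Z} \in \mathcal{V}_q$ for all sufficiently large integers $N$.
\end{enumerate}
\end{thm}

In particular, an arbitrarily weak modulation of the homogeneous ASEP destroys the principle. At $q = 0$ we can decide every case.

\begin{thm}
\label{classification}
The following statements hold.
\begin{enumerate}
\item The ASEP with parameters $(0, r)$ satisfies the Jensen-Varadhan principle if and only if $r \in \mathcal{R}$ is constant.
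\item The $K$-exclusion process violates the principle for every $K \ge 2$.
\item Each nonconstant $r \in \mathcal{R}$ belongs to $\mathcal{V}_q$ for all sufficiently small $q \ge 0$.
\end{enumerate}
\end{thm}

We do not know whether every nonconstant $r$ violates the principle at every $q \in (0,1)$.

\section{The Free Energy}
\label{FreeEnergy}

For $\alpha, \beta > 0$ and a height function $h$, define
\[
W(h, x) = e^{-\alpha (h(x) + x) - \beta h(x)}; \qquad Z_t(x) = \E \big[ W(h_t, x) \big]; \qquad Z_t = \sum_{x \in \Z} Z_t(x).
\]
Since $h_t \ge w_0$, we have $Z_t(x) \le W(w_0, x)$, which is summable. The \emph{free energy} is
\[
\Lambda(\alpha, \beta) = \lim_{t \to \infty} t^{-1} \log Z_t,
\]
when this limit exists. It is nonpositive, and it is convex by H\"older's inequality. We call it \emph{submodular} if
\begin{equation}
\label{quadrangle}
\Lambda(\alpha_1, \beta_1) + \Lambda(\alpha_2, \beta_2) \le \Lambda(\alpha_1, \beta_2) + \Lambda(\alpha_2, \beta_1) \qquad \text{whenever } \alpha_1 < \alpha_2 \text{ and } \beta_1 < \beta_2.
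\end{equation}
The theorems follow from the next four propositions.

\begin{prop}
\label{necessary}
If a model satisfies the Jensen-Varadhan principle, then its free energy exists and is submodular.
\end{prop}

\begin{prop}
\label{continuity}
The free energy $\Lambda = \Lambda_{q, r, \varepsilon}$ exists for all $q \in [0,1)$, $r \in \mathcal{R}$, and admissible $\varepsilon \ge 0$. If $q_n \to q < 1$, $r^{(n)} \to r$ in $\mathcal{R}$, and $\varepsilon_n \to 0$, then $\Lambda_{q_n, r^{(n)}, \varepsilon_n} \to \Lambda_{q, r, 0}$ pointwise. The periods of the $r^{(n)}$ need not be bounded.
\end{prop}

\begin{prop}
\label{modulated}
Fix $q \in [0,1)$, and let $r$ and $\theta$ be as in part (2) of Theorem \ref{generic}. For all sufficiently large $N$, the free energy of the ASEP with rates $\theta(x/N) r_x$ is not submodular.
\end{prop}

\begin{prop}
\label{tasep}
Let $q = \varepsilon = 0$, and let $r$ be either a nonconstant element of $\mathcal{R}$ or the sequence \eqref{kexclusion} with $K \ge 2$. If the free energy exists, then it is not submodular.
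\end{prop}

\begin{proof}[Proofs of Theorems \ref{generic} and \ref{classification} Assuming These Propositions]
Let $\mathcal{V}_q$ be the set of $r$ for which $\Lambda_{q, r, 0}$ is not submodular. A failure of \eqref{quadrangle} is a strict inequality among four values of $\Lambda$. By Proposition \ref{continuity}, it persists under small changes of $q$ and $r$, and for small $\varepsilon > 0$. Hence $\mathcal{V}_q$ is open, and Proposition \ref{necessary} gives part (1) of Theorem \ref{generic}. Part (2) is Proposition \ref{modulated}. Taking $\theta$ uniformly close to $1$ there shows that $\mathcal{V}_q$ is dense.

The violations in Theorem \ref{classification} follow from Propositions \ref{necessary} and \ref{tasep}, and part (3) then follows from Proposition \ref{continuity}. The homogeneous TASEP is known to satisfy the principle. For $r \equiv 1$, the rate function of its current \cite{Jo, S1} is \eqref{rate} below with $H(\rho) = \rho(1 - \rho)$ and $m(d\rho) = d\rho / (\rho(1-\rho))$; see also \cite{J, QT, V}.
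\end{proof}

\begin{rem}
The following heuristic, which is not used in the proofs, explains Proposition \ref{tasep} for $K$-exclusion. For large $\alpha$ and $\beta$, the main contribution to $Z_t$ comes from holding the step in place, at cost $1$ per unit time. The step can move one site by releasing $K$ holes or $K$ particles. It can also release one particle together with one hole and not move. This suggests that $\Lambda \approx -1 + e^{-K\alpha} + e^{-K\beta} + e^{-\alpha - \beta}$. The last term has the wrong sign for \eqref{quadrangle}, and at $\alpha = \beta$ it is of lower order only if $K = 1$.
\end{rem}

\section{Proof of Proposition \ref{necessary}}
\label{Quadrangle}

Fix a flux and an entropy. For $a, b > 0$, define
\begin{equation}
\label{rate}
I(a, b) = \int \big( H(\rho) - a \rho - b (1 - \rho) \big)_+ \, m(d\rho).
\end{equation}
Since $|H(\rho)| \le C \rho(1 - \rho)$, this function is bounded and continuous.

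\begin{lem}
\label{contraction}
For either functional in Definition \ref{jv}, we have $\inf \{ \mathcal{I}(g) : g(1, a - b) \le b \} = I(a, b)$.
\end{lem}

\begin{proof}
Set $v = a - b$ and $\ell(\rho) = b + v\rho = a\rho + b(1-\rho)$. Let $L$ be the Lipschitz constant of $H$.

We first prove the lower bound. Let $g$ be a weak solution. Since $|\partial_t g| \le L \min\{u, 1 - u\}$, we have $g(t, x) = g(0, x)$ for $|x| \ge Lt$. Thus
\[
A_\rho(t) = \int_{\R} \big( \rho \mathbf{1}_{x < 0} - u(t, x) \wedge \rho \big) \, dx
\]
tends to $0$ with $t$. For any $v' \in \R$, bounding $u \wedge \rho$ by $\rho$ to the left of $v'$ and by $u$ to its right gives $A_\rho(t) \ge - \rho v' - g(t, v')$.

Let $\psi_n(t, x) = \chi_n(t) \zeta(x)$ be test functions with values in $[0,1]$, where $\zeta = 1$ on $[-L, L]$, and where $\chi_n$ increases on $[0, 1/n]$, equals $1$ on $[1/n, 1 - 1/n]$, and then decreases. We have
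\[
\langle \mu_\rho, \psi_n \rangle = - \int_0^1 \chi_n'(t) A_\rho(t) \, dt + H(\rho) \int_0^1 \chi_n(t) \, dt,
\]
and therefore
\begin{equation}
\label{production}
\liminf_{n \to \infty} \langle \mu_\rho, \psi_n \rangle \ge H(\rho) - \rho v' - g(1, v').
\end{equation}
If $g(1, v) \le b$, then taking $v' = v$ yields $\mathcal{I}_{\mathrm{kin}}(g) \ge I(a, b)$.

If $H$ is concave, we may also take $v'$ to be a supergradient of $H$ at $\rho$. Then $(\partial_t + v' \partial_x) g = H(u) - v' u \le H(\rho) - v' \rho$, so the right side of \eqref{production} is nonnegative. The left side is thus at least $(H(\rho) - \ell(\rho))_+$. Moreover, $|\langle \mu_\rho, \psi_n \rangle| \le C \min\{\rho, 1 - \rho\}$ uniformly in $n$. The bound by $\rho$ is immediate, and the bound by $1 - \rho$ follows on adding $\partial_t u + \partial_x H(u) = 0$ to $\mu_\rho$. Fatou's lemma now gives $\mathcal{I}_{\mathrm{JV}}(g) \ge I(a, b)$.

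For the upper bound it suffices to consider $\mathcal{I}_{\mathrm{kin}}$, since $\mathcal{I}_{\mathrm{JV}} \le \mathcal{I}_{\mathrm{kin}}$. Recall Hopf's formula: for $\rho_1 \le \rho_2$, the function
\[
g_{\rho_1, \rho_2}(t, x) = \max_{\rho_1 \le \rho \le \rho_2} \big( t H(\rho) - x \rho \big)
\]
is the height of the entropy solution with initial density $\rho_2$ on the left and $\rho_1$ on the right. All its productions $\mu_\rho$ are nonpositive. If $H \le \ell$ everywhere, then $g_{0,1}(1, v) \le b$ and $g_{0,1}$ has zero cost.

Otherwise, let $\rho_- < \rho_+$ be the smallest and largest roots of $H = \ell$. Since $a, b > 0$, we have $H < \ell$ outside $[\rho_-, \rho_+]$. Set $g = g_{\rho_+, 1}$ for $x \le vt$ and $g = g_{0, \rho_-}$ for $x \ge vt$. Both pieces equal $bt$ on the line $x = vt$, so $g$ is a weak solution with $g(1, v) = b$. Its density has traces $\rho_+$ and $\rho_-$ on the left and right of that line. Hence $\mu_\rho$ is nonpositive off the line, and on the line its density with respect to $dt$ is $(H(\rho) - \ell(\rho)) \mathbf{1}_{\rho_- < \rho < \rho_+}$. So $\mathcal{I}_{\mathrm{kin}}(g) = I(a, b)$.
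\end{proof}

\begin{proof}[Proof of Proposition \ref{necessary}]
Let $E_t(a, b)$ be the event that $h_t(\lfloor (a - b) t \rfloor) \le bt$. Lemma \ref{contraction}, applied at $(a, b)$ and at $(a - \delta, b - \delta)$ for small $\delta$, shows that $t^{-1} \log \P[E_t(a, b)] \to - I(a, b)$. We claim that
\begin{equation}
\label{legendre}
\Lambda(\alpha, \beta) = \sup_{a, b > 0} \big( - \alpha a - \beta b - I(a, b) \big).
\end{equation}
The lower bound holds since $Z_t \ge e^{-(\alpha a + \beta b) t} \P[E_t(a, b)]$. For the upper bound, write
\[
Z_t = \sum_{i, j \ge 0} e^{-\alpha i - \beta j} \, \P[h_t(i - j) = j].
\]
The terms with $\max\{i, j\} > Mt$ are negligible if $M$ is large. For each other term, choose $a, b \in \delta \Z$ with $a - i/t$ and $b - j/t$ in $[\delta, 2\delta]$. Since $h_t(x)$ is nonincreasing and $h_t(x) + x$ is nondecreasing in $x$, the event $h_t(i - j) = j$ implies $E_t(a, b)$ once $\delta t \ge 1$. Only finitely many pairs $(a, b)$ occur. Letting $t \to \infty$ and then $\delta \to 0$ proves \eqref{legendre}.

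The rest is a lattice argument in the manner of Topkis \cite{T}. Given $(a, b)$ and $(a', b')$, consider the points $(a \vee a', b \wedge b')$ and $(a \wedge a', b \vee b')$. For each $\rho$, the values of the linear form $a\rho + b(1 - \rho)$ at the two new points have the same sum as at the two old points, and are at least as close together. By convexity of the positive part,
\[
I(a \vee a', b \wedge b') + I(a \wedge a', b \vee b') \le I(a, b) + I(a', b').
\]
Also $\alpha_1 (a \vee a') + \alpha_2 (a \wedge a') \le \alpha_1 a + \alpha_2 a'$ and $\beta_2 (b \wedge b') + \beta_1 (b \vee b') \le \beta_1 b + \beta_2 b'$. Use the new points in \eqref{legendre} for the two terms on the right side of \eqref{quadrangle}. Taking the supremum over the old points gives \eqref{quadrangle}.
\end{proof}

\section{Time Graphs}
\label{Graphs}

In this section and the next, we fix $q_0 \in (0, 1)$, $R > 0$, and $\alpha, \beta > 0$, and we set $\gamma = \alpha + \beta$. We consider all models with $q \le q_0$, $r \in \mathcal{R}$, $\max r_x \le R$, and $0 \le \varepsilon \le \min\{1, 1/(2R)\}$. Constants depend only on $q_0, R, \alpha, \beta$. In particular, they do not depend on the period of $r$.

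\subsection{Basic Properties}

The collection of all marks is the \emph{time graph} of the model \cite{A, H}. We evolve all initial data with the same time graph. By \eqref{marks}, the evolution preserves the pointwise order of height functions and commutes with adding constants. It also preserves the pointwise order of particle configurations, because each mark sorts the contents of two sites.

We record two estimates. First, a given bond receives no right mark during a given time interval of length $s$ with probability at least $e^{-2R(s+1)}$.

Second, the height at $x$ at time $s$ can depend on data at distance $n$ from $x$ only if there are marks at the bonds $x, x + 1, \ldots, x + n - 1$, or at $x, x - 1, \ldots, x - n + 1$, occurring at decreasing times in $(0, s]$. By a union bound over these times, such a chain has probability at most
\begin{equation}
\label{speed}
2 (4Rs)^n / n!.
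\end{equation}
Off this event, that height is determined by the initial heights and the marks in $[x - n, x + n]$.

\subsection{An Approximate Variational Formula}

Let $h_t^y$ be the evolution of $w_y$. Every height function satisfies $f = \min_y (f(y) + w_y)$, so its evolution $f_t$ satisfies
\begin{equation}
\label{monotone}
f_t(x) \le f(y) + h_t^y(x) \qquad \text{for all } y.
\end{equation}
We need a converse that fails only with superexponentially small probability. For an integer $T \ge 1$, let $\tau = T$ if $\varepsilon = 0$, and let $\tau = \varepsilon \lceil T / \varepsilon \rceil$ otherwise. The law of the time graph is invariant under the time shift by $\tau$.

\begin{lem}
\label{variational}
For all sufficiently large $T$, every height function $f$, and every $x \in \Z$,
\[
\P \Big[ f_\tau(x) < \min_{|y - x| \le T^2} \big( f(y) + h_\tau^y(x) \big) - T^{3/4} \Big] \le e^{-T^{5/4}}.
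\]
\end{lem}

The proof compares the labels of second class particles with a blocking measure, an idea we take from Bal\'azs and Sepp\"al\"ainen \cite{BS}. Approximate variational formulas for the homogeneous models appear in \cite{ACH}.

\begin{proof}
For $i \le j$, let $f^{[i, j]} = \min_{i \le y \le j} (f(y) + w_y)$. This agrees with $f$ on $[i, j]$, its sites $z \le i$ are full, and its sites $z > j$ are empty. We claim that, for $i < l < j$ and $s > 0$,
\begin{equation}
\label{split}
\P \Big[ \min \big\{ f_\tau^{[i, l]}(x), f_\tau^{[l, j]}(x) \big\} - f_\tau^{[i, j]}(x) \ge s \Big] \le C q_0^{s^2/2}.
\end{equation}

The three particle configurations satisfy $\eta^{[i, l]} \le \eta^{[i, j]} \le \eta^{[l, j]}$ at time $0$, and hence at all times. The outer two differ at a finite and constant number of sites, which we call discrepancies. Let $\sigma_t$ be the word obtained by reading $\eta_t^{[i, j]}$ at the discrepancies from left to right. Then $\sigma_0 = 0 \cdots 0 1 \cdots 1$.

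The functions $f_t^{[l, j]}$ and $f_t^{[i, j]}$ agree far to the right. So their difference at $x$ is the number of zeros of $\sigma_t$ to the right of bond $x$. Likewise, $f_t^{[i, l]}$ and $f_t^{[i, j]}$ agree far to the left, and their difference at $x$ is the number of ones of $\sigma_t$ to the left of bond $x$. On the event in \eqref{split} we therefore have $\operatorname{inv}(\sigma_\tau) \ge s^2$, where $\operatorname{inv}$ counts the pairs in which a one precedes a zero.

We may sample the marks without directions, and then direct each to the right with probability $1/(1+q)$, independently. Use one supply of directions for the marks that fall between two discrepancies, and another for all other marks. The outer two configurations do not depend on the first supply, so we condition on everything else. Then $\sigma$ undergoes a deterministic finite sequence of updates. Each one puts two adjacent letters in increasing order with probability $1/(1+q)$, and in decreasing order otherwise.

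Each update preserves the measure $q^{\operatorname{inv}(\sigma)}$, and this measure dominates the unit mass at $\sigma_0$. Hence $\P[\sigma_\tau = \sigma] \le q^{\operatorname{inv}(\sigma)}$. The number of words with given content and $n$ inversions is at most the number $p(n)$ of partitions of $n$. Since $\sum_n p(n) q_0^{n/2} < \infty$, this proves \eqref{split}.

Now bisect $[x - T^2, x + T^2]$ repeatedly until all intervals have length one. This takes at most $2T^2$ splits, in $d = \lceil \log_2 (2T^2) \rceil$ generations. Each $f^{[y, y+1]}$ equals $f(y) + w_y$ or $f(y+1) + w_{y+1}$. Apply \eqref{split} with $s = T^{3/4}/d$ to every split, and apply \eqref{speed} with $n = T^2$ to replace $f$ by $f^{[x - T^2, x + T^2]}$. The exceptional probabilities sum to less than $e^{-T^{5/4}}$ for large $T$.
\end{proof}

\section{Proof of Proposition \ref{continuity}}
\label{Blocks}

We approximate $\Lambda$ by a quantity that involves the model only up to a bounded time. Define
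\[
Q_s(y, x) = \E \Big[ e^{-\alpha (h_s^y(x) + x - y) - \beta h_s^y(x)} \Big].
\]
Since $h_s^y \ge w_y$, we have $Q_s(y, x) \le e^{-\min\{\alpha, \beta\} |x - y|}$. If bond $y$ receives no right mark, then $w_y$ does not move. Hence
\begin{equation}
\label{kernellower}
Q_s(y, x) \ge e^{-2R(s + 1) - \gamma |x - y|}.
\end{equation}

A \emph{$T$-path} is a sequence of integers $y_0, \ldots, y_n$ with $|y_i - y_{i-1}| \le T^2$. Let $S_n$ be the maximum of $\sum_{i=1}^n \log Q_\tau(y_{i-1}, y_i)$ over all $T$-paths. It is attained, by periodicity, and it is subadditive in $n$. Define $\lambda_T = \lim_n S_n / (n \tau)$.

\begin{lem}
\label{block}
The free energy exists, and $0 \le \Lambda(\alpha, \beta) - \lambda_T \le C T^{-1/4}$ for all sufficiently large $T$.
\end{lem}

\begin{proof}
By \eqref{monotone} and the Markov property,
\begin{equation}
\label{concatenate}
Z_{(n+1)\tau}(x) \ge Z_{n\tau}(y) \, Q_\tau(y, x).
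\end{equation}
An optimal $T$-path can be translated so that it starts within a fixed even period of $r$. So $Z_{n\tau} \ge c \, e^{S_n}$, where $c > 0$ may depend on the model but not on $n$.

For the reverse inequality, let $f$ be a height function. Let $B$ be the number of left marks at bond $x$ up to time $\tau$. Then $f_\tau(x) \ge f(x) - B$ and $\E[e^{2\gamma B}] \le e^{CT}$. By the Cauchy-Schwarz inequality, the exceptional event of Lemma \ref{variational} contributes at most $W(f, x) e^{CT - T^{5/4}/2}$ to $\E[W(f_\tau, x)]$. For large $T$ this is at most $W(f, x) Q_\tau(x, x)$, by \eqref{kernellower}. Off that event, we bound the maximum over $y$ by the sum. Thus
\[
\E \big[ W(f_\tau, x) \big] \le 2 e^{\gamma T^{3/4}} \sum_{|y - x| \le T^2} W(f, y) \, Q_\tau(y, x).
\]
Iterating gives $Z_{n\tau} \le Z_0 \big( 2 (2T^2 + 1) e^{\gamma T^{3/4}} \big)^n e^{S_n}$.

Finally, $Z_{t + s} \ge e^{-2R(s+1)} Z_t$, since the height at a bond cannot increase without a right mark there. This controls the times between multiples of $\tau$. So all limit points of $t^{-1} \log Z_t$ lie in $[\lambda_T, \lambda_T + C T^{-1/4}]$. As $T$ is arbitrary, the limit exists.
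\end{proof}

The next lemma is the finite-window argument of \cite{A}, with rates that depend on the bond.

\begin{lem}
\label{kernel}
For each $T$ and $\delta > 0$, there exist $n$ and $\delta' > 0$ with the following property. Let $|x - y| \le T^2$. Suppose that two models satisfy $\varepsilon, \varepsilon' \le \delta'$, $|q - q'| \le \delta'$, and $|r_z - r_z'| \le \delta'$ for $|z - x| \le n$. Then $| \log Q_\tau(y, x) - \log Q'_{\tau'}(y, x) | \le \delta$.
\end{lem}

\begin{proof}
Both kernels are expectations of random variables in $[0,1]$, and both are bounded below by \eqref{kernellower}. So it suffices to couple the models so that the two heights at $x$ agree with probability close to $1$. By \eqref{speed}, for large $n$ it suffices that the marks in $[x - n, x + n]$, listed in order of time, agree with probability close to $1$.

For two ASEPs this follows from thinning. To compare a vertex model with the ASEP of the same $(q, r)$, couple each update of a bond with the Poisson marks on that bond in the preceding time interval of length $\varepsilon$. For fixed $n$ and $T$, the two lists then agree with probability $1 - O(\varepsilon)$.
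\end{proof}

\begin{proof}[Proof of Proposition \ref{continuity}]
Existence is part of Lemma \ref{block}. For fixed $T$, Lemma \ref{kernel} shows that $\log Q_\tau(y, x)$ converges along the given sequence of models, uniformly over $|x - y| \le T^2$. Also $\tau \to T$. Hence $\lambda_T$ converges. The error in Lemma \ref{block} is uniform along the sequence, so letting $T \to \infty$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{modulated}}
\label{Modulation}

From now on $\varepsilon = 0$. We will show that, under a slow modulation, the optimal $T$-paths stay where the rates are smallest. The free energy then depends only on $\alpha + \beta$ near the diagonal, and a convex function of $\alpha + \beta$ is submodular only where it is affine.

\subsection{The Free Energy on the Diagonal}

We begin with an inequality form of G\"artner's transform \cite{G}.

\begin{lem}
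\label{linear}
Suppose that $e^{-\alpha - \beta} \ge q$. Let $\lambda \in \R$ and $A \in \mathcal{R}$ satisfy
\[
e^{-\alpha} A_{x+1} + e^{-\beta} A_{x-1} - (1 + e^{-\alpha - \beta}) A_x \le \lambda A_x / r_x \qquad \text{for all } x.
\]
Then $\Lambda(\alpha, \beta) \le \lambda$.
\end{lem}

\begin{proof}
Write $s = e^{-\alpha - \beta}$ and $W_x = W(h, x)$, and let $\mathcal{L}$ be the generator. We claim that
\[
r_x^{-1} \mathcal{L} W_x \le \big( s^{\eta(x)} + s^{1 - \eta(x+1)} - 1 - s \big) W_x = e^{-\alpha} W_{x-1} + e^{-\beta} W_{x+1} - (1 + s) W_x.
\]
Both sides vanish if $\eta(x) = \eta(x+1)$, and both equal $(s - 1) W_x$ if $\eta(x) > \eta(x+1)$. In the remaining case the claim reads $q (s^{-1} - 1) \le 1 - s$, which holds. Summing against $A_x$, we find that $Y_t = \sum_x A_x Z_t(x) / r_x$ satisfies $Y_t' \le \lambda Y_t$. Since $Y_t$ is comparable to $Z_t$, the lemma follows.
\end{proof}

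Set $\varphi(\gamma) = \Lambda(\gamma/2, \gamma/2)$, and let $\overline{Q}_s$ be the kernel $Q_s$ at the point $(\gamma/2, \gamma/2)$. For any $\alpha, \beta$ with $\alpha + \beta = \gamma$, we have
\begin{equation}
\label{tilt}
Q_s(y, x) = e^{(\beta - \alpha)(x - y)/2} \, \overline{Q}_s(y, x).
\end{equation}

\begin{lem}
\label{diagonal}
The function $\varphi$ is convex and is not affine on $(0, \infty)$. The kernel $\overline{Q}_s$ is symmetric, and $\log \overline{Q}_s(y, x) \le s \varphi(\gamma)$ for all $s > 0$ and $x, y \in \Z$.
\end{lem}

\begin{proof}
We have $Z_t(0) \ge e^{-r_0 t}$, so $-r_0 \le \varphi \le 0$. Since $\E[h_t(0)] \le r_0 t$, Jensen's inequality gives $\varphi(\gamma) \ge - \gamma r_0$, so $\varphi(0+) = 0$. When $e^{-\gamma} \ge q$, Lemma \ref{linear} with $A \equiv 1$ gives $\varphi(\gamma) \le - (1 - e^{-\gamma/2})^2 \min r_x < 0$. Thus the convex function $\varphi$ is bounded and nonconstant, and so it is not affine.

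For the symmetry, give site $i$ the initial color $\pi_0(i) = i$. Let a right mark put the smaller of the two colors at its bond on the right, and let a left mark put it on the left. The color-position symmetry of Borodin and Bufetov \cite{BB}, which allows rates that depend on the bond (see \cite{AAV} for constant rates), states that the permutations $\pi_s$ and $\pi_s^{-1}$ have the same law. Therefore $h_s^y(x) = \# \{ i > x : \pi_s(i) \le y \}$ has the law of
\[
\# \{ i \le y : \pi_s(i) > x \} = h_s^x(y) + y - x.
\]
This is the symmetry of $\overline{Q}_s$.

For the ASEP, \eqref{concatenate} holds with any $s > 0$ in place of $\tau$. Applying it along the sequence $y, x, y, x, \ldots$ gives the last claim.
\end{proof}

\subsection{Slowly Modulated Rates}

Let $\varphi$ and $\overline{Q}$ refer to the rates $r$. A superscript $N$ refers to the rates $\theta(x/N) r_x$. Write $\theta_0 = \min \theta$.

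\begin{lem}
\label{flat}
There is a constant $c > 0$ such that $\lim_{N \to \infty} \Lambda^N(\alpha, \beta) = \theta_0 \, \varphi(\alpha + \beta)$ whenever $|\alpha - \beta| \le c (\alpha + \beta)$.
\end{lem}

\begin{proof}
Choose $\theta_1 > \theta_0$ and an interval of length $3l < 1$ on which $\theta \ge \theta_1$. Let $J$ be its middle third. Set $\xi = \theta_0 / \theta_1$ and $c = (1 - \xi) l$. Write $\gamma = \alpha + \beta$, and fix a large $T$.

Multiplying all rates by a constant is a change of time. So Lemma \ref{kernel} shows that, as $N \to \infty$,
\begin{equation}
\label{local}
\log \overline{Q}^N_T(y, x) - \log \overline{Q}_{\theta(y/N) T}(y, x) \to 0, \qquad \text{uniformly over } |x - y| \le T^2.
\end{equation}

For the upper bound, let $U : \R \to \R$ be continuous, with slope $(\beta - \alpha)/(2l)$ where $x/N \in J + \Z$ and slope $0$ elsewhere. Then $U(x) - (\beta - \alpha) x / 2$ is periodic, and hence bounded. By \eqref{tilt}, we may therefore compute $\lambda_T^N$ with $\log Q_T^N(y, x)$ replaced by
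\[
D(y, x) = \log \overline{Q}_T^N(y, x) + U(x) - U(y).
\]
Let $|x - y| \le T^2$. For large $N$, Lemma \ref{diagonal} and \eqref{local} give
\[
\log \overline{Q}_T^N(y, x) \le \theta(y/N) T \varphi(\gamma) + 1.
\]
If $U(x) = U(y)$, then $D(y, x) \le \theta_0 T \varphi(\gamma) + 1$, because $\varphi \le 0$. Otherwise $\theta(y/N) \ge \theta_1$, once $lN \ge T^2$. We also have $\log \overline{Q}_T^N(y, x) \le - \gamma |x - y| / 2$. Averaging the two bounds with weights $\xi$ and $1 - \xi$ gives
\[
D(y, x) \le \xi \big( \theta_1 T \varphi(\gamma) + 1 \big) - \frac{(1 - \xi) \gamma}{2} |x - y| + \frac{|\beta - \alpha|}{2l} |x - y| \le \theta_0 T \varphi(\gamma) + 1.
\]
Hence $\lambda_T^N \le \theta_0 \varphi(\gamma) + 1/T$.

For the lower bound, apply Lemma \ref{block} to the rates $\theta_0 r$ at the point $(\gamma/2, \gamma/2)$. It provides $x$ and $y$ with $|x - y| \le T^2$ and
\[
\log \overline{Q}_{\theta_0 T}(y, x) \ge T \theta_0 \varphi(\gamma) - C T^{3/4}.
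\]
Translate this pair by a multiple of the period of $r$, depending on $N$, so that $y/N$ tends to a minimum point of $\theta$. By Lemma \ref{kernel}, the same inequality then holds for $\overline{Q}_T^N(y, x)$ when $N$ is large, with a larger $C$. Along the $T$-path $y, x, y, x, \ldots$, the exponential factors in \eqref{tilt} cancel. The symmetry of $\overline{Q}_T^N$ thus gives $\lambda_T^N \ge \theta_0 \varphi(\gamma) - C T^{-1/4}$.

The lemma follows from Lemma \ref{block}, on letting $N \to \infty$ and then $T \to \infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{modulated}]
By Lemma \ref{diagonal}, there is a point $\gamma > 0$ with no neighborhood on which $\varphi$ is affine. By convexity, $\varphi(\gamma - d) + \varphi(\gamma + d) > 2 \varphi(\gamma)$ for every $d \in (0, \gamma)$. Take $d = c \gamma$, where $c < 1$ is the constant from Lemma \ref{flat}, and set
\[
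\alpha_1 = \beta_1 = \frac{\gamma - d}{2}; \qquad \alpha_2 = \beta_2 = \frac{\gamma + d}{2}.
\]
As $N \to \infty$, the left side of \eqref{quadrangle} tends to $\theta_0 \big( \varphi(\gamma - d) + \varphi(\gamma + d) \big)$, and the right side tends to $2 \theta_0 \varphi(\gamma)$. So \eqref{quadrangle} fails for large $N$.
\end{proof}

\section{Proof of Proposition \ref{tasep}}
\label{Total}

Rescale time so that $\min r_x = 1$. Let $k$ be an even period of $r$, and let $p \in (0, 1)$ be the fraction of bonds with $r_x = 1$. We call these bonds \emph{slow}. For $\kappa \in (0, 1)$, define $\alpha = \alpha(\kappa) > 0$ by
\begin{equation}
\label{alpha}
e^{-k \alpha} = \prod_{x = 1}^{k} \Big( 1 - \frac{1 - \kappa}{r_x} \Big).
\end{equation}
The proposition follows from the next two lemmas, applied with $\kappa$ small.

\subsection{The Bound Implied by Submodularity}

\begin{lem}
\label{upper}
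If $\Lambda$ is submodular, then $\Lambda(\alpha, \alpha) \le -1 + 2\kappa$.
\end{lem}

\begin{proof}
Suppose first that all rates are finite. Define $A_0 = 1$ and $e^{-\alpha} A_{x+1} = \big( 1 - (1 - \kappa)/r_x \big) A_x$. By \eqref{alpha}, this sequence is periodic. It satisfies the hypothesis of Lemma \ref{linear} with $\lambda = -1 + \kappa + C e^{-\beta}$, where $C$ does not depend on $\beta$. The recursion run in the opposite direction does the same with the two arguments of $\Lambda$ exchanged. Therefore
\begin{equation}
\label{edges}
\limsup_{\beta \to \infty} \Lambda(\alpha, \beta) \le -1 + \kappa; \qquad \limsup_{\beta \to \infty} \Lambda(\beta, \alpha) \le -1 + \kappa.
\end{equation}

For $K$-exclusion, replace the infinite rates by a large number $M$. This lowers the heights, and so it raises $\Lambda$. For fixed $\alpha$, the solution $\kappa_M$ of \eqref{alpha} tends to $\kappa$ as $M \to \infty$. Hence \eqref{edges} holds in this case as well.

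If $y$ is a slow bond, then $Z_t \ge e^{-t} W(w_0, y)$, so $\Lambda \ge -1$ everywhere. For $\beta > \alpha$, submodularity thus gives $\Lambda(\alpha, \alpha) - 1 \le \Lambda(\alpha, \beta) + \Lambda(\beta, \alpha)$. Now let $\beta \to \infty$.
\end{proof}

\subsection{A Lower Bound on the Diagonal}

\begin{lem}
\label{lower}
There is a constant $c > 2$ such that $\Lambda(\alpha, \alpha) \ge -1 + c \kappa$ for all sufficiently small $\kappa$.
\end{lem}

\begin{proof}
By \eqref{monotone}, we have $Z_t \ge W(w_0, y) \, \E[ e^{-2\alpha h_t^y(y)} ]$ for any bond $y$. So it suffices to bound $\E[e^{-2\alpha h_t(0)}]$ from below after any translation of the rates. We translate them so that bond $0$ is slow, and so that bond $1$ is also slow if there are two adjacent slow bonds. No translation is needed for $K$-exclusion.

We use the standard last passage representation (see \cite{Jo, S2}). Let $\omega(i, j)$, for $i, j \ge 1$, be independent exponential variables of rates $r_{i-j}$, equal to $0$ if the rate is infinite. Let $G_n$ be the largest total weight of an up-right path from $(1, 1)$ to $(n, n)$. Then $h_t(0) < n$ if and only if $G_n > t$.

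Set $\lambda = 1 - c\kappa$. It suffices to find $c > 2$ and $n$ such that, for all small $\kappa$,
\begin{equation}
\label{goal}
e^{-2 \alpha n} \, \E \big[ e^{\lambda G_n} \big] > 1.
\end{equation}
Indeed, $G_{jn}$ dominates a sum of $j$ independent copies of $G_n$. Also, for every $j$,
\[
\int_0^\infty \lambda e^{\lambda t} \, \E \big[ e^{-2\alpha h_t(0)} \big] \, dt \ge e^{-2\alpha jn} \int_0^\infty \lambda e^{\lambda t} \, \P[G_{jn} > t] \, dt = e^{-2\alpha jn} \big( \E[ e^{\lambda G_{jn}} ] - 1 \big).
\]
Under \eqref{goal} the right side is unbounded in $j$. The integral on the left then diverges, which forces $\Lambda(\alpha, \alpha) \ge - \lambda$.

By \eqref{alpha}, $e^{-2\alpha}$ is asymptotic to a positive constant times $\kappa^{2p}$ as $\kappa \to 0$. A weight of rate $1$ has $\E[e^{\lambda \omega}] = (c\kappa)^{-1}$. There are three cases.

\emph{Case 1: bonds $0$ and $1$ are slow.} The staircase path $(1,1), (2,1), (2,2), \ldots$ collects $2n - 1$ weights of rate $1$. So the left side of \eqref{goal} is at least a constant times $\kappa^{2pn - (2n - 1)}$. Since $p < 1$, the exponent is negative for large $n$, and we may take $c = 3$.

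\emph{Case 2: $p < 1/2$.} Take $n = 1$ and $c = 3$. The left side of \eqref{goal} is of order $\kappa^{2p - 1}$, which tends to infinity.

\emph{Case 3: neither of these holds.} Then the slow bonds are exactly the even ones. For odd $x$, let $\nu_x = (1 - 1/r_x)^{-1}$, which is the mean of $e^{\omega}$ for a weight of rate $r_x$. Let $\nu$ be the geometric mean of these numbers over a period. By \eqref{alpha}, $e^{-2\alpha} \sim \kappa / \nu$.

Define a symmetric matrix $\mathsf{M}$, indexed by $2\Z$, by $\mathsf{M}(x, x \pm 2) = \nu_{x \pm 1}$ and $\mathsf{M}(x, x) = 1$, with all other entries zero. We claim that
\begin{equation}
\label{chains}
\liminf_{\lambda \uparrow 1} \, (1 - \lambda)^n \, \E \big[ e^{\lambda G_n} \big] \ge \mathsf{M}^{n-1}(0, 0).
\end{equation}
Call a sequence $0 = x_1, x_2, \ldots, x_n = 0$ with increments in $\{-2, 0, 2\}$ a \emph{chain}. Its points $(j + x_j/2, \, j - x_j/2)$ lie on an up-right path from $(1,1)$ to $(n,n)$. When $x_{j+1} = x_j \pm 2$, this path collects a weight of rate $r_{x_j \pm 1}$ between the $j$-th point and the next.

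Fix $L > 0$. For each chain, consider the event that its $n$ weights exceed $L$, while all other weights in $[1, n]^2$ with $i - j$ even are at most $L$. These events are disjoint. By independence, the one for a given chain contributes to $\E[e^{\lambda G_n}]$ at least
\[
\Big( \frac{e^{-(1 - \lambda) L}}{1 - \lambda} \Big)^n (1 - e^{-L})^{n^2} \prod_{j : \, x_{j+1} \ne x_j} \Big( 1 - \frac{\lambda}{r_{(x_j + x_{j+1})/2}} \Big)^{-1}.
\]
Summing over chains, and letting $\lambda \uparrow 1$ and then $L \to \infty$, proves \eqref{chains}.

Since $\mathsf{M}$ is symmetric, nonnegative, and irreducible, $\limsup_n \mathsf{M}^n(0, 0)^{1/n}$ equals its norm on $\ell^2(2\Z)$. Testing on indicators of long intervals shows that this norm is at least $1$ plus twice the arithmetic mean of the $\nu_x$. It is therefore at least $1 + 2\nu$. So there exist $n$ and $c > 2$ with $\mathsf{M}^{n-1}(0, 0) > (c \nu)^n$. By \eqref{chains}, the lower limit of the left side of \eqref{goal} as $\kappa \to 0$ is at least $(c\nu)^{-n} \mathsf{M}^{n-1}(0, 0) > 1$.
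\end{proof}

\end{document}
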